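# The growth rate of Stillman's bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P(d,n)$ be the largest projective dimension of the quotient of a polynomial ring by $n$ forms of degree at most $d$. Ananyan and Hochster proved that $P(d,n)$ is finite and conjectured that it is $O_d(n^d)$. We disprove this conjecture for every $d\ge2$ and determine the true growth rate. Over every field, $P(2,n)=2^{\Theta(n)}$, and for $d\ge3$ and $n\ge7$,
$$2\uparrow^{d-1}(n-6)\le P(d,n)\le 2\uparrow^{d-1}(n+4).$$
We also show that no primitive recursive function of the degree bounds the regularity of nondegenerate prime ideals. The upper bound comes from a regularization by relative rank, adapted from Lampert's work on small ideals.

## 1. Introduction

Fix a field $k$. Polynomial rings are standard graded over $k$ and have finitely many variables. Let $P(d,n)$ and $\operatorname{Reg}(d,n)$ be the suprema of $\operatorname{pd}(R/I)$ and $\operatorname{reg}(R/I)$, taken over all polynomial rings $R$ and all ideals $I$ generated by at most $n$ forms of positive degree at most $d$.

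For algebraically closed $k$, let $B(d,n)$ be the least $B$ such that any such forms lie in a subalgebra generated by a regular sequence of at most $B$ forms of degree at most $d$. The ring $R$ is free over such a subalgebra, so Hilbert's syzygy theorem gives $P(d,n)\le B(d,n)$.

Stillman asked whether $P(d,n)$ is finite. Ananyan and Hochster [AH1] proved that all three functions are finite. Their growth rates have remained open.

### Previous results

**Lower bounds.** For fixed $d$, the best lower bounds we know of are polynomial in $n$. McCullough [M1] gave examples of order $n^d$. For three generators, Beder et al. [B+] proved $P(p^2,3)\ge p^{p-1}$, and [GMM, §1] records the stronger bound $P(d,3)>((d-1)/4)^{(d-1)/2}$.

**Upper bounds.** Ananyan and Hochster [AH2] proved
$$P(2,n)\le 2^{n+1}(n-2)+4$$
for $n\ge2$, and gave recursive bounds in degrees 3 and 4. Caviglia, Liang and Meng [CLM, Theorem A] proved, in Knuth's arrow notation, that for $d,n\ge2$,
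$$P(d,n)\le (d+1)\uparrow^{d^2+d-2}\big((d+1)^n\big).$$

**Conjectures.** Ananyan and Hochster [AH2, Conjecture 11.4] conjectured that $P(d,n)\le C_dn^d$. For an ideal of height $h$ generated by $n$ quadrics, the conjectured bound is $h(n-h+1)$; see [HMMS] and [GMM, Conjecture 1.2]. The latter bound holds for $h=2$ [HMMS], and a nearby linear bound holds for $h=3$ [GMM].

**Prime ideals.** McCullough and Peeva [MP] disproved the Eisenbud–Goto conjecture by showing that no polynomial in the degree bounds the regularity of nondegenerate primes. McCullough [M2] obtained lower bounds of doubly exponential type, both for primes and for three-generated ideals. Over algebraically closed fields a bound in terms of the degree exists [C+], and [CLM] gives one of Ackermann type.

### New results

Define
$$A_2(n)=2^n,\qquad A_d(0)=1,\qquad A_d(n+1)=A_{d-1}(A_d(n))\quad(d\ge3).$$
Thus $A_d(n)=2\uparrow^{d-1}n$, and $A_3(n)$ is a tower of $n$ twos.

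**Theorem 1.** *Over every field, for all $d\ge3$ and $n\ge7$,*
$$A_d(n-6)\le P(d,n)\le A_d(n+4),$$
$$A_d(n-7)\le \operatorname{Reg}(d,n)\le A_d(n+7).$$
*If $k$ is algebraically closed, then $B(d,n)$ satisfies the same bounds as $P(d,n)$. The upper bounds hold for all $n\ge0$.*

**Theorem 2.** *Over every field, $P(2,n)\ge3^{n/6}$ for $n\ge2$. Hence $P(2,n)=2^{\Theta(n)}$. Moreover, there is an ideal $I$ of height $6$, generated by $7$ quadrics, with $\operatorname{pd}(R/I)=13$.*

So the polynomial conjecture fails in every degree $d\ge2$, and the bound $h(n-h+1)$ already fails for seven quadrics. We do not determine the base of the exponential for quadrics.

**Theorem 3.** *Over every field and for every $e\ge3$, there exist*

1. *an ideal generated by three forms of degree $2e+6$, and*
2. *a nondegenerate homogeneous prime ideal of codimension $3$ and degree $2(2e+7)^3$,*

*whose quotient rings have projective dimension and regularity at least $A_e(e)$.*

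The Ackermann function $e\mapsto A_e(e)$ eventually exceeds every primitive recursive function. So Stillman's problem has no primitive recursive bound, even for three generators, and neither does the Eisenbud–Goto problem.

### Method and credit

Lampert [La] proved, under restrictions on the field, that $n$ forms of bounded degree lie in an *ideal* generated by a highly regular sequence of length polynomial in $n$. His key idea, developed from work with Ziegler [LZ], is to arrange forms in layers, measure the rank of each layer modulo the ideal of the earlier layers, and give each layer its own rank threshold.

We apply this idea to *subalgebras*. Proposition 8 shows, in every characteristic, that polynomially large rank relative to an arbitrary regular sequence forces a form to be a nonzerodivisor. It uses a variant of the Taylor expansion lemma of [KLP], which also underlies [La]. Regularizing with a separate threshold for each layer then gives the upper bounds, with the additive constants in Theorem 1.

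Our examples are also built in layers. Modulo the earlier layers, one new form imposes as many equations as the previous layer has variables. The device of extracting coefficients by multiplying into the socle appears, for ideals of pure powers, in [M1], [B+] and [M2]. The new points are an invariant that allows this device to be iterated without raising the degree, and a version for quadrics. The latter uses a long list of equations contained in a two-generated ideal.

Theorem 1 also shows that the polynomial bound for small ideals in [La] has no analogue for small subalgebras.

### Elementary facts about $A_d$

By induction, $A_d$ is strictly increasing, $A_d(1)=2$, and $A_d(n)\ge2^n$. Also
$$A_d(4)\ge2d+5,\tag{1}$$
because $A_2(4)=16$ and $A_{d+1}(4)=A_d(A_{d+1}(3))\ge A_d(8)\ge A_d(4)+4$.

## 2. Frames

Let $I\subset R$ be a homogeneous ideal. A *socle form* for $I$ is a form $\sigma\notin I$ whose product with every variable lies in $I$.

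**Definition.** A *frame of size $N$* for $I$ consists of a socle form $\sigma$, linear forms $y_1,\dots,y_N$, and forms $u_1,\dots,u_N$ such that
$$u_jy_i\equiv\delta_{ij}\,\sigma\pmod I\qquad(1\le i,j\le N).\tag{2}$$

By (2), the $y_i$ are linearly independent. The existence of a socle form means that $R/I$ has depth zero. The Auslander–Buchsbaum formula and the local cohomology description of regularity therefore give
$$\operatorname{pd}(R/I)=\dim R\ge N,\qquad \operatorname{reg}(R/I)\ge\deg\sigma.\tag{3}$$

For $d\ge2$ and $n\ge1$, let $C(d,n)$ be the largest size of a frame for an ideal generated by at most $n$ forms of degree exactly $d$. It is nondecreasing in $n$.

The ideal $(x_1^d,\dots,x_n^d)\subset k[x_1,\dots,x_n]$ has the frame
$$\sigma=(x_1\cdots x_n)^{d-1},\qquad y_i=x_i,\qquad u_i=\sigma/x_i.$$
Hence
$$n\le C(d,n)\le P(d,n).\tag{4}$$

**Lemma 4 (packing).** *Let $\sigma$ be a socle form for $I\subset R$. Suppose that (2) holds for some forms $u_j$ and some forms $y_1,\dots,y_N$ of a common degree $c$.*

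*Let $S$ be a polynomial ring in new variables. Let $J\subset S$ be generated by at most $rN$ forms of degree $e$, and let $(\tau;z_i;v_i)$ be a frame of size $M$ for $J$.*

*Then there are forms $F_1,\dots,F_r$ of degree $c+e$ such that*
$$I'=(I,F_1,\dots,F_r)\subset R\otimes_kS$$
*has the frame $(\sigma\tau;\,z_i;\,\sigma v_i)$ of size $M$.*

*Proof.* List the generators of $J$ as $g_{li}$, for $1\le l\le r$ and $1\le i\le N$, padding with zeros. Put
$$F_l=\sum_{i=1}^N y_ig_{li}.$$
By (2), $u_iF_l\equiv\sigma g_{li}$ modulo $I$. Thus $\sigma J\subset I'$.

The variables of $R$ multiply $\sigma$ into $I$, and those of $S$ multiply $\tau$ into $J$. So every variable multiplies $\sigma\tau$ into $I'$. Likewise $\sigma v_jz_i\equiv\delta_{ij}\sigma\tau$ modulo $I'$.

Finally, $I'\subset(I,J)$, and $\sigma\otimes\tau$ is nonzero in $(R/I)\otimes_k(S/J)$. Hence $\sigma\tau\notin I'$. ∎

Taking $c=1$ and $e=d-1$ gives
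$$C(d,n+r)\ge C\big(d-1,\ r\,C(d,n)\big)\qquad(d\ge3,\ n,r\ge1).\tag{5}$$
For $r=1$ this is the recursion that defines $A_d$. To start it, we need exponential growth in degree two.

## 3. Quadrics

We would like to pack the quadrics $az_l-bz_{l-1}$, but Lemma 4 would produce cubics. However, these quadrics all lie in the small ideal $(a,b)$. This allows us to replace each cubic by two quadrics.

**Lemma 5.** *Suppose that $I\subset R$ has a frame $(\sigma;y_i;u_i)$ of size $N$. Let $r\ge1$, and assume that $M=rN-1\ge2$. Put*
$$R'=R[a,b,w_1,\dots,w_r,z_1,\dots,z_M],\qquad z_0=z_{M+1}=0.$$
*Let $I'\subset R'$ be generated by $I$ and the $2r$ quadrics*
$$Q_c=\sum_{i=1}^Ny_iz_{(c-1)N+i}-bw_c,\qquad Q'_c=\sum_{i=1}^Ny_iz_{(c-1)N+i-1}-aw_c\qquad(1\le c\le r).$$
*Then $I'$ has a frame of size $M$, with socle form $\sigma b^{M-1}z_1$ and linear forms $z_1,\dots,z_M$.*

*Proof.* Put $g_l=az_l-bz_{l-1}$ for $1\le l\le M+1$, and let $J=(g_1,\dots,g_{M+1})$. We have
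$$aQ_c-bQ'_c=\sum_{i=1}^Ny_i\,g_{(c-1)N+i}.$$
Multiplying by each $u_i$ shows that $\sigma J\subset I'$.

*The frame relations.* Modulo $J$, for $1\le i\le M$,
$$a^iz_i\equiv b^iz_0=0,\qquad b^{M+1-i}z_i\equiv a^{M+1-i}z_{M+1}=0,\qquad a^{i-1}z_i\equiv b^{i-1}z_1.\tag{6}$$
Put $\tau=b^{M-1}z_1$ and $v_j=a^{j-1}b^{M-j}$ for $1\le j\le M$. Then
$$v_jz_i\equiv\delta_{ij}\tau\pmod J.$$
Indeed, the three congruences in (6) handle $i<j$, $i>j$ and $i=j$, respectively. It follows that $(\sigma v_j)z_i\equiv\delta_{ij}\sigma\tau$ modulo $I'$.

*Every variable multiplies $\sigma\tau$ into $I'$.* The variables of $R$ multiply $\sigma$ into $I$. By (6) with $i=1$, both $a\tau$ and $b\tau$ lie in $J$.

Given $i$, choose $j\ne i$, which is possible because $M\ge2$. Then $z_i\tau\equiv z_iv_jz_j\equiv0$ modulo $J$.

Since $\sigma y_i\in I$, the relation $\sigma Q_c\in I'$ gives $\sigma bw_c\in I'$. As $b$ divides $\tau$, we get $w_c\sigma\tau\in I'$.

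*The form $\sigma\tau$ is not in $I'$.* Let $T=k[a,b,\xi_1,\dots,\xi_{M+1}]$ and
$$K=(a\xi_1,\ b\xi_{M+1})+(a\xi_{l+1}-b\xi_l:\ 1\le l\le M).$$
Define an $R[a,b]$-algebra map $\varphi:R'\to(R/I)\otimes_k(T/K)$ by
$$z_l\mapsto b\xi_l\quad(1\le l\le M),\qquad w_c\mapsto\sum_{i=1}^Ny_i\,\xi_{(c-1)N+i}.$$
For every $1\le l\le M+1$ we have $\varphi(z_l)=b\xi_l$ and $\varphi(z_{l-1})=a\xi_l$. Hence $\varphi(Q_c)=\varphi(Q'_c)=0$, so $\varphi(I')=0$. Since $\varphi(\sigma\tau)=\sigma\otimes b^M\xi_1$, it suffices to prove that $b^M\xi_1\notin K$.

Let $\lambda:T\to k$ be the linear functional that equals $1$ on the monomials
$$a^{l-1}b^{M+1-l}\xi_l\qquad(1\le l\le M+1)$$
and $0$ on all other monomials. It vanishes on all multiples of $a\xi_1$ and of $b\xi_{M+1}$. For a monomial $\mu$ and $1\le l\le M$, both $\lambda(\mu a\xi_{l+1})$ and $\lambda(\mu b\xi_l)$ equal $1$ if $\mu=a^{l-1}b^{M-l}$, and both equal $0$ otherwise. Thus $\lambda(K)=0$, whereas $\lambda(b^M\xi_1)=1$. ∎

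Consequently,
$$C(2,n+2r)\ge r\,C(2,n)-1\qquad(n,r\ge2).\tag{7}$$

**Proof of Theorem 2.** With $r=3$, inequality (7) reads
$$C(2,n+6)-\tfrac12\ge3\big(C(2,n)-\tfrac12\big).$$
Write $n=m+6h$ with $2\le m\le7$. For these $m$ we have $m-\frac12\ge3^{m/6}$. By (4),
$$P(2,n)\ge C(2,n)\ge(m-\tfrac12)3^h\ge3^{n/6}.$$
An exponential upper bound is given by [AH2], or by Lemma 9 below.

For the last assertion, consider the following ideal of $k[x_1,\dots,x_4,z_1,z_2,z_3,t_1,t_2,t_3,a,b,w]$:
$$\begin{aligned}I=\big(\,&x_1^2,\ x_2^2,\ x_3^2,\ x_4^2,\quad x_1z_1+x_2z_2+x_3z_3-bw,\\ &x_2z_1+x_3z_2+x_4z_3-aw,\quad z_1t_1+z_2t_2+z_3t_3\,\big).\end{aligned}$$
The first six generators come from Lemma 5 with $N=4$ and $r=1$. In the ring without the $t_i$, their ideal has a frame with socle form $\rho=x_1x_2x_3x_4b^2z_1$ and linear forms $z_1,z_2,z_3$.

Applying (2) for this frame to the seventh generator gives $\rho t_i\in I$ for each $i$. Setting the $t_i$ to zero shows that $\rho\notin I$. So $\rho$ is a socle form for $I$, and the projective dimension is the number of variables, which is $13$.

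The zero set of $I$ is defined by $x_1=\dots=x_4=0$, $aw=bw=0$ and $\sum z_it_i=0$. So the height is $h=4+1+1=6$, and $h(n-h+1)=12$. ∎

## 4. Lower bounds in higher degree

**Proposition 6.** *For $d\ge3$ and $n\ge1$, we have $C(d,n+6)\ge A_d(n)+6$.*

*Proof.* From (4) and (7), with $r=3$ and $r=2$ respectively,
$$C(2,12)\ge17,\qquad C(2,4h+9)\ge8\cdot2^h+1\quad(h\ge0).$$
From (4) and (5), with $n=3$ and $r=4$,
$$C(d,7)\ge C(d-1,12).$$

For $d=3$ we prove the stronger inequality $C(3,n+6)\ge4A_3(n)+9$. For $n=1$ it says $C(3,7)\ge17$, which follows from the inequalities above. Suppose it holds for $n$, and put $h=A_3(n)$. By (5),
$$C(3,n+7)\ge C(2,4h+9)\ge8\cdot2^h+1\ge4\cdot2^h+9=4A_3(n+1)+9.$$

For $d\ge4$ we use induction on $d$, and then on $n$. First,
$$C(d,7)\ge C(d-1,12)\ge12\ge A_d(1)+6.$$
Next, by (5) and the two induction hypotheses,
$$C(d,n+7)\ge C\big(d-1,A_d(n)+6\big)\ge A_{d-1}(A_d(n))+6=A_d(n+1)+6.\qquad∎$$

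**Proof of the lower bounds in Theorem 1.** The bounds for $P$ and $B$ follow from Proposition 6 and (4).

For regularity, take an ideal generated by at most $n-1$ forms of degree $d$ with a frame of size $N=C(d,n-1)$. We have $N\ge A_d(n-7)$, by Proposition 6 if $n\ge8$ and by (4) if $n=7$. Apply Lemma 4 with $r=1$ and
$$J=(z_1^{d-1},\dots,z_N^{d-1}).$$
The frame of $J$ has size $N$, and its socle form has degree $N(d-2)\ge N$. This proves the following statement.

> $(*)$ For $d\ge3$ and $n\ge7$, some ideal generated by at most $n$ forms of degree $d$ has a frame whose size and socle degree are both at least $A_d(n-7)$.

Now apply (3). ∎

For Theorem 3 we use the following result.

**Theorem** (McCullough–Peeva [MP, Theorem 1.6]). *Let $I\subset S$ be minimally generated by $m\ge2$ forms of degrees $d_1,\dots,d_m$, over any field. There is a nondegenerate homogeneous prime $\mathfrak p$ in a standard graded polynomial ring $R$, of codimension $m$ and degree $2\prod_i(d_i+1)$, such that*
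$$\operatorname{reg}(R/\mathfrak p)=\operatorname{reg}(S/I)+2+\sum_i d_i,\qquad \operatorname{pd}(R/\mathfrak p)=\operatorname{pd}(S/I)+m-1.$$

**Proof of Theorem 3.** Put $N=e+7$ and $D=N-1+e=2e+6$. Let $J$ be the ideal given by $(*)$ for $N$ forms of degree $e$.

The ideal $(x^D,y^D)\subset k[x,y]$ has the socle form $\sigma=(xy)^{D-1}$. Condition (2) holds with
$$y_i=x^{i-1}y^{N-i},\qquad u_i=\sigma/y_i\qquad(1\le i\le N).$$
Indeed, for $i\ne j$ one of the two exponents of $u_jy_i$ is at least $D$.

Lemma 4, with $c=N-1$ and $r=1$, gives an ideal $(x^D,y^D,F)$ with $\deg F=D$. It has a frame whose size and socle degree are at least $A_e(e)$. By (3), this proves part 1.

The three generators are minimal, because a quotient by two forms has projective dimension at most two. The theorem of McCullough and Peeva now gives part 2. ∎

## 5. Relative rank and nonzerodivisors

Projective dimension and regularity are unchanged by field extension. From now on we therefore assume that $k$ is algebraically closed, of any characteristic.

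For a form $f$ of degree $d\ge2$, let $\operatorname{rk}(f)$ be the least $r\ge0$ such that $f=\sum_{i=1}^rg_ih_i$ with $g_i,h_i$ forms of positive degree. Following [LZ] and [La], the *relative rank* of $f$ on a homogeneous ideal $I$ is
$$\operatorname{rk}_I(f)=\min\{\operatorname{rk}(f+g):g\in I_d\}.$$

The next lemma is a variant of the Taylor expansion lemma in [KLP]; see also [La, §2].

**Lemma 7.** *Let $Z$ be a reduced algebraic set in affine space, and let $p$ be a smooth point at which $Z$ has codimension $c$. If a form $F$ of degree $d\ge2$ vanishes on $Z$ and $\nabla F(p)=0$, then $\operatorname{rk}(F)\le(d-1)c$.*

*Proof.* In the local ring at $p$, the ideal of $Z$ is generated by elements $g_1,\dots,g_c$ with independent gradients at $p$. Write $F=\sum_lg_lh_l$ in that ring. Then
$$0=\nabla F(p)=\sum_lh_l(p)\nabla g_l(p),$$
so $h_l(p)=0$ for every $l$.

Let $g_l^{(j)}$ and $h_l^{(j)}$ be the degree $j$ parts of the power series $g_l(p+x)$ and $h_l(p+x)$. The degree $d$ part of $F(p+x)$ is $F(x)$. Hence
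$$F=\sum_{l=1}^c\sum_{j=1}^{d-1}g_l^{(j)}h_l^{(d-j)}.\qquad∎$$

**Proposition 8.** *Let $f_1,\dots,f_m$, with $m\ge0$, be a regular sequence of forms of degrees $d_i\le d$. Let $f_0$ be a form of degree $d_0=d\ge2$ such that*
$$\operatorname{rk}_{(f_1,\dots,f_m)}(f_0)>(d-1)(m+1)^d.$$
*Then $f_1,\dots,f_m,f_0$ is a regular sequence.*

*Proof.* Let $V$ be the ambient vector space. Choose an $m$-dimensional subspace $U\subset V$ on which $f_1,\dots,f_m$ have no common zero other than $0$. Define
$$Z=\{x\in V:\ f_i(u+x)=f_i(u)\text{ for all }u\in U\text{ and }0\le i\le m\}.$$

Expand $f_i(u+x)-f_i(u)$ in coordinates on $U$. Only monomials in $u$ of degree at most $d-1$ occur, and there are at most $(m+1)^{d-1}$ of these. Their coefficients are forms of positive degree in $x$. Hence $Z$ is a nonempty cone whose components have codimension at most $(m+1)^d$. Taking $u=0$ shows that every $f_i$ vanishes on $Z$.

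Let $p$ be a smooth point of the reduced set $Z$. Put $E=\{i\ge1:d_i=d\}$. If $\nabla f_0(p)=\sum_{i\in E}a_i\nabla f_i(p)$ for some scalars $a_i$, then Lemma 7 gives
$$\operatorname{rk}\Big(f_0-\sum_{i\in E}a_if_i\Big)\le(d-1)(m+1)^d,$$
contrary to the hypothesis. So there is a vector $w\in V$ with
$$\nabla f_0(p)\cdot w=1,\qquad \nabla f_i(p)\cdot w=0\quad(i\in E).$$

Since $Z$ is a cone, $f_i(u+\alpha p)=f_i(u)$ for all $u\in U$ and $\alpha\in k$. We can therefore write
$$f_i(u+\alpha p+\beta w)=f_i(u)+\sum_{\substack{j\ge0,\ l\ge1\\ j+l\le d_i}}c_{i,j,l}(u)\,\alpha^j\beta^l,$$
where $c_{i,d_i-1,1}=\nabla f_i(p)\cdot w$.

Substitute $\alpha=\varepsilon^{-1}s$ and $\beta=\varepsilon^{d-1}s$, and call the result $G_i^\varepsilon(u,s)$. It is a form of degree $d_i$ on $U\oplus k$. The exponent of $\varepsilon$ in the $(j,l)$ term is
$$l(d-1)-j\ \ge\ ld-d_i\ \ge\ 0.$$
It is zero only when $l=1$, $d_i=d$ and $j=d-1$. So $G_i^\varepsilon$ is polynomial in $\varepsilon$, and
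$$G_i^0=f_i(u)\quad(1\le i\le m),\qquad G_0^0=f_0(u)+s^d.$$

These $m+1$ forms in $m+1$ variables have no nonzero common zero. The resultant of $G_0^\varepsilon,\dots,G_m^\varepsilon$ is therefore a nonzero polynomial in $\varepsilon$. Choose $\varepsilon\ne0$ at which it does not vanish.

The linear map
$$U\oplus k\to V,\qquad (u,s)\mapsto u+s(\varepsilon^{-1}p+\varepsilon^{d-1}w)$$
then sends no nonzero vector to a common zero of $f_0,\dots,f_m$. In particular it is injective, and its image is an $(m+1)$-dimensional subspace meeting their zero set only at the origin. So that zero set has codimension $m+1$, and the forms are a regular sequence. ∎

## 6. Relative regularization and the upper bounds

We begin with degree two. The following bound is essentially that of [AH2]. We include a proof because we need to allow linear forms.

**Lemma 9.** $B(2,n)\le n2^{n+1}$.

*Proof.* We maintain a list of $\ell$ linear forms and $q$ quadrics generating an algebra that contains the given forms. At each stage we discard redundant linear forms, so that the remaining ones are independent. Let $\Lambda$ be their zero set.

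Suppose that the list is not a regular sequence. Then the zero set of the quadrics in $\Lambda$ has a smooth point $p$ at which its codimension in $\Lambda$ is some $c<q$. The gradients at $p$ of the restricted quadrics lie in the $c$-dimensional conormal space. So some nontrivial linear combination $F$ of the quadrics satisfies $\nabla(F|_\Lambda)(p)=0$. By Lemma 7, $\operatorname{rk}(F|_\Lambda)\le q-1$.

Thus $F$ is a sum of multiples of the $\ell$ linear forms and at most $q-1$ further products. We may replace one quadric by at most $\ell+2(q-1)$ new linear forms. This at most doubles $\ell+2q$.

Initially $\ell+2q\le2n$, and there are at most $n$ replacements. ∎

**Proposition 10.** *Let $d\ge3$, and suppose that $B(d-1,\cdot)$ is finite. Put*
$$\pi_d(x)=2d(x+1)^{d+1},\qquad g(x)=B(d-1,\pi_d(x)).$$
*Then $B(d,n)\le g^{\circ n}(0)$, where $g^{\circ n}$ denotes the $n$-th iterate.*

*Proof.* Considering independent variables shows that $B(d-1,x)\ge x$. So $g$ is nondecreasing and $g(x)\ge x+1$. It follows that
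$$g(x+i-1)\le g^{\circ i}(x)\qquad(i\ge1).\tag{8}$$

We maintain a regular sequence $L$ of forms of degree less than $d$, a vector space $W$ of forms of degree $d$, and an integer $j\ge0$, such that
$$\text{the given forms lie in }k[L,W],\qquad |L|\le g^{\circ j}(0),\qquad j+\dim W\le n.\tag{9}$$

To start, let $W$ be the span of the given forms of degree $d$, and let $j$ be the number of the other given forms. If $j=0$, take $L$ empty. Otherwise those $j$ forms lie in $k[L]$ for some regular sequence $L$ with
$$|L|\le B(d-1,j)\le g(j-1)\le g^{\circ j}(0).$$

Given (9), put $m=|L|$. Choose a basis $h_1,\dots,h_q$ of $W$ greedily, taking $h_i$ to minimize $\operatorname{rk}_{(L)}$ on $W\setminus\operatorname{span}(h_1,\dots,h_{i-1})$. The numbers $r_i=\operatorname{rk}_{(L)}(h_i)$ are nondecreasing.

The degree $d$ part of the ideal $(L,h_1,\dots,h_{i-1})$ is $(L)_d+\operatorname{span}(h_1,\dots,h_{i-1})$. The choice of $h_i$ therefore gives
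$$\operatorname{rk}_{(L,h_1,\dots,h_{i-1})}(h_i)=r_i.$$

*Case 1: $r_i>(d-1)(m+i)^d$ for all $i$.* This includes the case $W=0$. By repeated use of Proposition 8, the sequence $L,h_1,\dots,h_q$ is regular. Its length is at most
$$g^{\circ j}(0)+n-j\le g^{\circ n}(0),$$
and we are done.

*Case 2: $r_i\le(d-1)(m+i)^d$ for some $i$.* Then $r_1,\dots,r_i$ all satisfy this bound. So each of $h_1,\dots,h_i$ is a sum of multiples of the $m$ elements of $L$ and at most $(d-1)(m+i)^d$ further products.

Collect $L$, all the multipliers, and all the factors of these products. This gives at most
$$m+im+2(d-1)\,i\,(m+i)^d\le2d(m+i)^{d+1}=\pi_d(m+i-1)$$
forms of positive degree less than $d$. They lie in $k[L']$ for a regular sequence $L'$ of forms of degree less than $d$ with
$$|L'|\le g(m+i-1)\le g^{\circ i}(m)\le g^{\circ(j+i)}(0),$$
by (8). Thus (9) holds for $L'$, $\operatorname{span}(h_{i+1},\dots,h_q)$ and $j+i$.

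Case 2 lowers $\dim W$, so we eventually reach Case 1. ∎

**Proof of the upper bounds in Theorem 1.** For $d\ge3$, let $g$ be as in Proposition 10 and put $s_{d,n}=\pi_d(g^{\circ n}(0))$. Then
$$s_{d,0}=2d,\qquad s_{d,n+1}=\pi_d\big(B(d-1,s_{d,n})\big),\qquad \pi_d(B(d,n))\le s_{d,n}.$$
We claim that
$$s_{d,n}+5\le A_d(n+4)\qquad(d\ge3,\ n\ge0).\tag{10}$$

First let $d=3$ and $s=s_{3,n}$. Since $s\ge6$, we have $s2^{s+1}+1\le2^{2s-2}$. By Lemma 9,
$$8s_{3,n+1}\le48\,(s2^{s+1}+1)^4\le2^{8s}.$$
Also $8s_{3,0}=48\le A_3(4)$. By induction, $8s_{3,n}\le A_3(n+4)$, which implies (10).

Now let $d\ge4$, and assume (10) for $d-1$. Given $x\ge0$, put $Y=A_{d-1}(x+4)\ge16$. Since $\pi_d(t)\le\pi_{d-1}(t)^2$ for $t\ge0$,
$$\pi_d(B(d-1,x))+5\le s_{d-1,x}^2+5\le Y^2\le2^Y\le A_{d-2}(Y)=A_{d-1}(x+5).$$
Taking $x=s_{d,n}$ gives
$$s_{d,n+1}+5\le A_{d-1}(s_{d,n}+5).$$
By (1), $s_{d,0}+5\le A_d(4)$. Induction on $n$ now proves (10). In particular,
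$$P(d,n)\le B(d,n)\le A_d(n+4).$$

It remains to bound the regularity. Let $I\subset R$ be generated by at most $n$ forms of degree at most $d$, and put $Y=A_d(n+4)$. Factor out a maximal $R/I$-regular sequence of linear forms. This preserves the graded Betti numbers and leaves $\operatorname{pd}(R/I)\le Y$ variables.

Caviglia and Sbarra [CS] proved, in every characteristic, that a homogeneous ideal generated in degrees at most $d$ in $N\ge2$ variables has regularity at most $(2d)^{2^{N-2}}$. After adding unused variables we may take $N=Y$. Since $2d\le Y$ by (1),
$$\operatorname{reg}(R/I)\le(2d)^{2^Y}\le2^{2^{2^Y}}\le A_{d-1}^{\circ3}(Y)=A_d(n+7).\qquad∎$$
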